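\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\CY}{\operatorname{CY}}
\newcommand{\np}[1]{\langle #1\rangle}

\begin{document}

\title[Envelopes and collapsing Calabi--Yau metrics]{Envelopes of differences and limits of\\ collapsing Calabi--Yau metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study whether Calabi--Yau metrics converge as currents when their classes tend nontangentially to a nef class of volume zero. We prove convergence, to a limit independent of the direction of approach, for every nef class on a compact holomorphic symplectic K\"ahler manifold, and in particular on a K3 surface. For an arbitrary compact K\"ahler manifold and volume form, we obtain the same conclusion when the class has numerical dimension one or contains a positive current with bounded potentials. No fibration is assumed. The main tool is an orthogonality relation for plurisubharmonic envelopes of differences, which persists when the volume vanishes. We also construct a projective fourfold on which the limit depends on the direction.
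\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a connected compact K\"ahler manifold of dimension $n$, and let $\mu$ be a smooth positive volume form of total mass one. By Yau's theorem \cite{Yau}, each K\"ahler class $\beta$ contains a unique K\"ahler form $\CY(\beta)$ with
\[
\CY(\beta)^n=(\beta^n)\,\mu .
\]
If $c_1(X)=0$ and $\mu$ is the Ricci-flat volume form, these are the Ricci-flat K\"ahler metrics of $X$. When $\beta$ tends to a nef class $\alpha$, the forms $\CY(\beta)$ have bounded mass, so they subconverge to positive currents in $\alpha$. The first question about such a degeneration is whether there is only one limit; see Tosatti's surveys \cite{Tos20,Tos21} for this problem and its context.

We say that $\CY$ has a \emph{nontangential limit} at $\alpha$ if there is a current $T$ such that $\CY(\alpha+t_j\beta_j)\to T$ weakly whenever $t_j\to0^+$ and the $\beta_j$ stay in a compact subset of the K\"ahler cone. This means in particular convergence along every ray $\alpha+t\beta$, with a limit independent of $\beta$.

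If $\alpha^n>0$, the limit exists and solves a Monge--Amp\`ere equation \cite{Tos09,BEGZ}. If $\alpha^n=0$, that equation reduces to $0=0$, and convergence has been established in two situations. In the first, $\alpha$ is pulled back by a fibration, and the limit is determined by an equation on the base \cite{GW,ST,Tos10,HT}. In the second, $\alpha$ contains only one positive current. This holds for many irrational classes on K3 surfaces and hyperk\"ahler manifolds \cite{FT23,SSV}, but the Levi-flat families of Koike and Uehara \cite{KU} show that it can fail. For a general nef class the potentials satisfy a uniform relative bound \cite{DGG,GPTW}, which does not identify the limit. Recent results on uniqueness and stability, such as \cite{DZZ,PSWZ}, concern big classes.

Our first result identifies the limit without a base. Let $k$ be the numerical dimension of $\alpha$. We say that $\alpha$ has \emph{full mass} if the $k$-th non-pluripolar power of a current with minimal singularities in $\alpha$ loses no mass (Definition~\ref{def:full}). This is the case whenever $\alpha$ contains a positive current with bounded potentials.

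\bigskip
\noindent{\bf Theorem~\ref{thm:main}.} \emph{If the nef class $\alpha\ne0$ has full mass, then $\CY$ has a nontangential limit $T$ at $\alpha$. It is the unique positive current with minimal singularities in $\alpha$ such that, for one and hence every K\"ahler form $\omega$,
\begin{equation}\label{eq:limit}
\int_X g\,\np{T^k}\wedge\omega^{n-k}=(\alpha^k\cdot\omega^{n-k})\int_X g\,d\mu
\end{equation}
whenever $g$ is a difference of two potentials with minimal singularities.}
\medskip

For a fibration, \eqref{eq:limit} is the equation of Song and Tian on the base. In general, the differences $g$ take the place of functions on a space of leaves which need not exist. In two important settings the hypothesis can be removed.

\bigskip
\noindent{\bf Theorem~\ref{thm:ndone}.} \emph{For every $X$ and $\mu$, the nontangential limit exists at every nef class of numerical dimension one. In particular, it exists at every nef class of a compact K\"ahler surface.}

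\bigskip
\noindent{\bf Theorem~\ref{thm:hk}.} \emph{On a compact K\"ahler manifold with a holomorphic symplectic form, the Ricci-flat K\"ahler metrics have a nontangential limit at every nef class.}
\medskip

This settles the convergence problem for all K3 surfaces and all hyperk\"ahler manifolds. For arbitrary K\"ahler manifolds the answer is negative.

\bigskip
\noindent{\bf Theorem~\ref{thm:example}.} \emph{There are a projective fourfold $X$, a volume form $\mu$, a nef class $\alpha$ and K\"ahler classes $\beta,\beta'$ such that $\CY(\alpha+t\beta)$ and $\CY(\alpha+t\beta')$ converge to different currents as $t\to0^+$.}
\medskip

We do not settle the problem on all Ricci-flat manifolds. Theorem~\ref{thm:main} reduces it to the conjecture that their nef classes admit bounded potentials, for which see \cite{FT18}. The remaining case is described in Section~\ref{sec:open}.

Our method comes from the work of \AA hag, Czy\.z, Lu and Rashkovskii on uniqueness in the Cegrell classes \cite[Section 3]{ACLR}. They compare two solutions by taking the plurisubharmonic envelope of their difference, whose Monge--Amp\`ere measure is carried by the contact set. Related envelopes on compact manifolds appear in \cite{DDL21,DDL23}. For a class of volume zero, the relevant measure is $\np{T^k}\wedge\omega^{n-k}$. For a general obstacle it is not carried by the contact set, because it spreads along the collapsed directions. We show in Theorem~\ref{thm:orth} that it is carried by the contact set when the obstacle is built from \emph{differences} of potentials. This gives both the equation \eqref{eq:limit} and the uniqueness of its solution.

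We borrow several other ideas. The use of orthogonality to derive an equation goes back to Berman and Boucksom \cite{BB}, and the induction in Theorem~\ref{thm:unique} is B\l ocki's \cite{Blo}. Theorem~\ref{thm:indep} adapts the argument of Chiose and Popovici \cite{Chi,Pop} behind the reverse Khovanskii--Teissier inequality \cite{LX}. Lemma~\ref{lem:dich} is modelled on Boucksom's Zariski decomposition \cite{Bou}. The fourfold is a family of variants of Serre's ruled surface, as studied in \cite{DPS}.

Section~\ref{sec:prelim} collects the pluripotential theory we need. Section~\ref{sec:unique} treats envelopes and uniqueness in classes of volume zero. The convergence theorems are proved in Section~\ref{sec:limits}, the example is constructed in Section~\ref{sec:example}, and Section~\ref{sec:open} lists open problems.

\section{Preliminaries}\label{sec:prelim}

We write $dd^c=\frac{i}{2\pi}\partial\bar\partial$ and fix a K\"ahler form $\omega_0$. In intersection numbers, a closed form stands for its class. Throughout, $\alpha\neq0$ is a nef class (at $\alpha=0$ the limit is trivially $0$), and $\theta$ is a smooth representative. We put
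\[
k=\max\{p:\alpha^p\cdot\omega_0^{n-p}>0\},\qquad l=n-k,\qquad T_w=\theta+dd^cw .
\]
Brackets $\np{\cdot}$ denote the non-pluripolar product \cite{BEGZ}. It is multilinear, local in the plurifine topology, and puts no mass on pluripolar sets. In degree one, $\np{T_w}={\bf 1}_{\{w>-\infty\}}T_w$, and this current is closed.

For a smooth closed real $(1,1)$-form $\eta$, let $P_\eta(h)$ be the largest $\eta$-psh function that is at most $h$ outside a pluripolar set. Put $V=P_\theta(0)$. Let $\M$ be the convex set of $\theta$-psh functions $w$ with \emph{minimal singularities}, meaning that $w-V$ is bounded. Then
\[
\D=\{c\,(a-b):\ c>0,\ a,b\in\M\}
\]
is a vector space of bounded functions, defined outside a pluripolar set, and it contains the constants.

We use the following known results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}
\item[(a)] \emph{(\cite{WN}, \cite[Theorem 1.1]{DDL18}.)} If $u_i\le v_i+C$ are $\eta_i$-psh, then
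$\int\np{\bigwedge_{i=1}^n(\eta_i+dd^cu_i)}\le\int\np{\bigwedge_{i=1}^n(\eta_i+dd^cv_i)}$.
\item[(b)] \emph{(\cite{Xia}, \cite[Theorem 1.2]{Lu}.)} Let $f,g$ be bounded differences of quasi-psh functions, and let $S$ be a product of $n-1$ closed positive $(1,1)$-currents. Then
\[
B_S(f,g):=-\int_X f\,\np{dd^cg\wedge S},
\]
defined by multilinearity, is symmetric in $f$ and $g$.
\item[(c)] \emph{(\cite[Theorem 2.7]{DDL23}; locally \cite[Theorem 2.7]{ACLR}.)} If $\eta$ lies in a big class, $h$ is quasi-continuous and $w=P_\eta(h)$ is $\eta$-psh, then $\np{(\eta+dd^cw)^n}$ is carried by $\{w=h\}$.
\item[(d)] \emph{(\cite[Theorem 1.9]{DGG}; see also \cite{BEGZ,GPTW}.)} Suppose that $\eta\le C_0\omega_0$ lies in a K\"ahler class, $\CY(\{\eta\})=\eta+dd^c\varphi$ and $\sup\varphi=0$. Then $\varphi\ge P_\eta(0)-C$, where $C$ depends only on $X,\omega_0,\mu,C_0$.
\item[(e)] \emph{(\cite{Dem,BK}.)} For every $\theta$-psh $w$ there are smooth $w_j\searrow w$ and $\varepsilon_j\searrow0$ such that $\Omega_j=\theta+\varepsilon_j\omega_0+dd^cw_j$ is K\"ahler.
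\item[(f)] \emph{(\cite{Dem}.)} A pseudoeffective class contains smooth forms $S_j\ge-\lambda_j\omega_0$, where the $\lambda_j\geq 0$ are continuous, uniformly bounded, and tend to $0$ outside a countable union of proper analytic subsets.
\end{enumerate}
\end{theorem}

We record three consequences. First, applying (a) in the classes $\alpha+\varepsilon\omega_0$ shows that the non-pluripolar product of more than $k$ currents in $\alpha$ vanishes. Second, suppose that $\eta_j\ge\theta$ lie in K\"ahler classes and converge smoothly to $\theta$. By (d), every $L^1$ limit of the normalized potentials of $\CY(\{\eta_j\})$ belongs to $\M$.

Third, let $\Theta$ be a smooth closed weakly positive $(n-2,n-2)$-form, let $R$ be a closed positive $(1,1)$-current with no mass on proper analytic subsets, and let $g\ge0$ be a bounded Borel function. If $G=gR\wedge\Theta$ is $dd^c$-closed, then (f) and dominated convergence give
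\begin{equation}\label{eq:psef}
G\cdot\gamma\ge0\quad\text{for every pseudoeffective class }\gamma .
\end{equation}

\begin{lemma}\label{lem:B}
The form $B_S$ is positive semidefinite, and so satisfies the Cauchy--Schwarz inequality. If $f=a-b$ is bounded and $a,b$ are $\eta$-psh, then $B_S(f,f)\le2\|f\|_\infty\int\np{(\eta+dd^ca)\wedge S}$.
\end{lemma}

\begin{proof}
Write $\sigma_a=\np{(\eta+dd^ca)\wedge S}$. By Theorem~\ref{thm:known}(a), the measures $\sigma_a$, $\sigma_b$ and $\sigma_{\max(a,b+c)}$ have the same mass. The last one equals $\sigma_a$ on $\{f>c\}$ and $\sigma_b$ on $\{f<c\}$. Hence $\sigma_b(f<c)\le\sigma_a(f\le c)$. Integration in $c$ gives $B_S(f,f)=\int f\,(d\sigma_b-d\sigma_a)\ge0$. The upper bound follows from the same formula.
\end{proof}

\begin{definition}\label{def:full}
The class $\alpha$ has \emph{full mass in degree $p$} if
\[
\int_X\np{T_V^p}\wedge\omega_0^{n-p}=\alpha^p\cdot\omega_0^{n-p}.
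\]
It has \emph{full mass} if this holds for $p=k$.
\end{definition}

By Theorem~\ref{thm:known}(a), $V$ may be replaced by any element of $\M$. If $V$ is bounded, then $\alpha$ has full mass by Stokes' theorem. Classes with $k=n$ also have full mass \cite{BEGZ}.

\begin{lemma}\label{lem:conv}
Assume that $\alpha$ has full mass in degree $p$. Let $w\in\M$, and let $w_j,\Omega_j$ be as in Theorem~\ref{thm:known}(e).
\begin{enumerate}
\item If uniformly bounded quasi-continuous functions $g_j$ converge in capacity to a quasi-continuous function $g$, then $g_j\Omega_j^p\to g\np{T_w^p}$ as currents.
\item If the $\psi_j$ are $C\omega_0$-psh with $\sup\psi_j=0$, then
\[
\lim_{M\to\infty}\limsup_{j\to\infty}\int_{\{\psi_j\le-M\}}\Omega_j^p\wedge\omega_0^{n-p}=0 .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\tau_N(x)=\min(1,\max(x+N,0))$. In the current $\tau_N(w_j)\Omega_j^p$ we may replace $w_j$ by the uniformly bounded function $\max(w_j,-N)$. The convergence theorem \cite[Theorem 4.26]{GZ} therefore gives
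\[
g_j\tau_N(w_j)\Omega_j^p\to g\,\tau_N(w)\np{T_w^p}.
\]
Take $g_j=1$ and use that the total masses converge. We obtain
\[
\lim_j\int(1-\tau_N(w_j))\,\Omega_j^p\wedge\omega_0^{n-p}=\int(1-\tau_N(w))\np{T_w^p}\wedge\omega_0^{n-p},
\]
and the right side tends to $0$ as $N\to\infty$. This proves (1). It also proves (2), because the Chern--Levine--Nirenberg inequality bounds $\int|\psi_j|\tau_N(w_j)\Omega_j^p\wedge\omega_0^{n-p}$ by a constant independent of $j$.
\end{proof}

To include the hyperk\"ahler case, we allow an auxiliary form.

\begin{definition}
Let $\Theta$ be a smooth closed weakly positive $(n-d,n-d)$-form, and let $1\le p\le d$. The pair $(\Theta,p)$ is \emph{admissible} if $\alpha$ has full mass in degree $p$, and $p$ is the largest integer at most $d$ with $\alpha^p\cdot\omega_0^{d-p}\cdot\Theta>0$. For $w\in\M$ and a K\"ahler form $\omega$, we then put
\[
\nu_w^\omega=\frac{\np{T_w^p}\wedge\omega^{d-p}\wedge\Theta}{\alpha^p\cdot\omega^{d-p}\cdot\Theta}.
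\]
\end{definition}

By Lemma~\ref{lem:conv}, $\nu_w^\omega$ is a probability measure. If $\alpha$ has full mass, then $(1,k)$ is admissible, and this is the pair we use unless another one is named.

After scaling and adding a constant, an element of $\D$ has the form
\begin{equation}\label{eq:g}
g=a-b,\qquad a,b\in\M,\qquad 1\le g\le R .
\end{equation}
Approximate $a,b,w$ as in Theorem~\ref{thm:known}(e), with common $\varepsilon_j$, and set
\[
g_j=\max(a_j,b_j+1)-\max(a_j-R,b_j)=\min\big(\max(a_j-b_j,1),R\big).
\]
Then $g_j\to g$ in capacity. Suppose $p<d$. Let $\rho$ be a bounded quasi-psh function, and let $Z$ be a product of $d-p-1$ closed positive $(1,1)$-currents with bounded potentials. Moving $dd^c$ from $\rho$ to $g_j$ gives
\begin{equation}\label{eq:small}
\Big|\int g_j\Omega_j^p\wedge dd^c\rho\wedge Z\wedge\Theta\Big|
\le2\|\rho\|_\infty\,(\alpha+\varepsilon_j\omega_0)^{p+1}\cdot\{Z\}\cdot\Theta .
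\end{equation}
For a fixed class $\{Z\}$, the intersection number on the right tends to $0$.

\begin{lemma}\label{lem:pair}
Let $(\Theta,p)$ be admissible with $p<d$. Let $g$ be as in \eqref{eq:g}, let $w\in\M$, and put $G=g\np{T_w^p}\wedge\Theta$. For smooth closed real $(1,1)$-forms $\eta_i$, the number $\int G\wedge\eta_1\wedge\dots\wedge\eta_{d-p}$ depends only on their classes. It vanishes if one of these classes is $\alpha$.
\end{lemma}

\begin{proof}
By multilinearity we may assume that $\eta_2,\dots,\eta_{d-p}$ are K\"ahler. The first claim then follows from \eqref{eq:small} and Lemma~\ref{lem:conv}. If $\eta_1$ is a K\"ahler form in $\alpha+\varepsilon\omega_0$, the number lies between $0$ and $R\,\alpha^p\cdot(\alpha+\varepsilon\omega_0)\cdot\eta_2\cdots\eta_{d-p}\cdot\Theta$. Let $\varepsilon\to0$.
\end{proof}

\section{Uniqueness in Classes of Volume Zero}\label{sec:unique}

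In this section $\alpha$ has full mass. We fix a K\"ahler form $\omega$ and write $\nu_w=\nu_w^\omega$. We begin with the orthogonality relation for envelopes of differences.

\begin{theorem}\label{thm:orth}
Let $u\in\M$ and $g\in\D$. Then $w=P_\theta(u+g)$ belongs to $\M$, and $\nu_w$ is carried by $\{w=u+g\}$.
\end{theorem}

\begin{proof}
Put $h=u+g$ and $w_t=P_{\theta+t\omega}(h)$ for $t>0$. Outside a pluripolar set,
\[
u-\|g\|_\infty\le w\le w_t\le h\le u+\|g\|_\infty .
\]
Thus $w\in\M$. As $t\searrow0$, the functions $w_t$ decrease to a $\theta$-psh function lying between $w$ and $h$, which must be $w$. So $\delta_t=w_t-w$ is uniformly bounded and decreases to $0$ outside a pluripolar set.

Consider the currents $\Omega=T_w+t\omega$ and $\Omega'=\theta+t\omega+dd^cw_t$. By Theorem~\ref{thm:known}(a), any non-pluripolar product of $n$ positive currents in $\alpha+t\omega$ with the singularity type of $V$ has the same mass $m_t>0$. Define probability measures
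\[
\sigma_t=\np{\Omega^n}/m_t,\qquad \sigma'_t=\np{\Omega'^n}/m_t .
\]
Since $\np{\Omega^n}=\sum_{p\le k}\binom np t^{n-p}\np{T_w^p}\wedge\omega^{n-p}$, we have $\sigma_t\to\nu_w$ in total variation. In particular,
\[
e_t:=\int\delta_t\,d\sigma_t\longrightarrow0 .
\]

Let $B=m_t^{-1}\sum_{i=0}^{n-1}B_{\Omega^i\wedge\Omega'^{n-1-i}}$. For every bounded difference $F$ of quasi-psh functions,
\[
\int F\,(d\sigma_t-d\sigma_t')=B(F,\delta_t).
\]
Taking $F=\delta_t$ and using Lemma~\ref{lem:B}, we find
\[
0\le B(\delta_t,\delta_t)\le e_t,\qquad \int\delta_t\,d\sigma'_t\le e_t .
\]

Now take $F=h-w\ge0$. This function belongs to $\D$, so $F=c(a-b)$ with $a,b\in\M$. Lemma~\ref{lem:B}, applied with $\eta=\theta+t\omega$, gives $B(F,F)\le C:=2nc\|F\|_\infty$. This bound is independent of $t$, and it is here that we use that the obstacle is built from differences. By Theorem~\ref{thm:known}(c), $F=\delta_t$ almost everywhere for $\sigma_t'$. Therefore
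\[
\int F\,d\sigma_t=\int\delta_t\,d\sigma_t'+B(F,\delta_t)\le e_t+\sqrt{Ce_t}.
\]
Letting $t\to0$ yields $\int F\,d\nu_w=0$.
\end{proof}

Taking envelopes of large multiples of a difference now gives uniqueness.

\begin{theorem}\label{thm:unique}
Let $u,v\in\M$ and $f=u-v$. If $\int f\,d\nu_v\le\int f\,d\nu_u$, then $f$ is constant.
\end{theorem}

\begin{proof}
For a list $\mathbf w$ of $k-1$ elements of $\M$, let $B_{\mathbf w}$ be the form $B_S$, where $S$ is the product of $\omega^l$ and the corresponding currents. Let $m=\alpha^k\cdot\omega^l$. We have
\[
0\ge m\int f\,(d\nu_v-d\nu_u)=\sum_{i=0}^{k-1}B_{u^i,v^{k-1-i}}(f,f),
\]
where exponents indicate repetition. So $B_{\mathbf w}(f,f)=0$ when all entries of $\mathbf w$ lie in $\{u,v\}$.

The same holds for every $\mathbf w$, by induction on the number of other entries. Indeed, since $dd^cf=T_u-T_v$,
\[
B_{w,\mathbf r}(f,f)-B_{v,\mathbf r}(f,f)=B_{u,\mathbf r}(f,w-v)-B_{v,\mathbf r}(f,w-v).
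\]
If $B_{u,\mathbf r}(f,f)=B_{v,\mathbf r}(f,f)=0$, the right side vanishes by the Cauchy--Schwarz inequality. Using that inequality once more, we get
\begin{equation}\label{eq:const}
m\int f\,(d\nu_v-d\nu_w)=\sum_{i=0}^{k-1}B_{w^i,v^{k-1-i}}(f,w-v)=0,\qquad w\in\M .
\end{equation}

For $s>0$ let $w_s=P_\theta(v+sf)$. Fix $c>\operatorname{ess\,inf}f$, where the essential infimum refers to $\mu$. Almost everywhere on the set $\{f<c\}$, which has positive volume, $w_s\le\sup v+sc$. Sup-normalized $\theta$-psh functions are bounded in $L^1$, so $\sup_Xw_s\le sc+C$ with $C$ independent of $s$. Hence $w_s\le V+sc+C\le v+sc+C'$. By \eqref{eq:const} and Theorem~\ref{thm:orth},
\[
\int f\,d\nu_v=\int f\,d\nu_{w_s}=\frac1s\int(w_s-v)\,d\nu_{w_s}\le c+\frac{C'}s .
\]
Thus $\int f\,d\nu_v\le\operatorname{ess\,inf}f$. The envelopes $P_\theta(v-sf)$ give in the same way $\int f\,d\nu_v\ge\operatorname{ess\,sup}f$. So $f$ is constant.
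\end{proof}

The measure $\nu_w^\omega$ depends on $\omega$, but its restriction to $\D$ does not.

\begin{theorem}\label{thm:indep}
For $g\in\D$, $w\in\M$ and K\"ahler forms $\omega,\omega'$, we have $\int g\,d\nu_w^\omega=\int g\,d\nu_w^{\omega'}$.
\end{theorem}

\begin{proof}
We may assume that $l\ge1$ and that $g$ is as in \eqref{eq:g}. Put
\[
G=g\np{T_w^k},\qquad G_j=g_j\Omega_j^k,\qquad \Lambda=\int G\wedge\omega^l,\qquad\Lambda'=\int G\wedge\omega'^l>0 .
\]
The continuous positive volume forms $\lambda_j=G_j\wedge\omega'^l$ have masses tending to $\Lambda'$.

Fix $t>0$ and a K\"ahler form $A$ in $\alpha+t\omega$. Approximate $\lambda_j$ closely from above by a smooth volume form and apply Yau's theorem. This gives K\"ahler forms $A_j=A+dd^c\psi_j$ with $\sup\psi_j=0$ and
\[
A_j^n\ge c_j\lambda_j,\qquad c_j\to(\alpha+t\omega)^n/\Lambda' .
\]
At a given point, diagonalize $\omega'$ with respect to $A_j$, and let $s_l$ be the $l$-th elementary symmetric function of the eigenvalues. Then $s_lA_j^l-\omega'^l$ is strongly positive, and $\binom nkA_j^k\wedge\omega'^l=s_lA_j^n$. Hence, as an inequality between densities,
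\[
\binom nk\,(G_j\wedge A_j^l)\,(A_j^k\wedge\omega'^l)\ge A_j^n\,\lambda_j\ge c_j\lambda_j^2 .
\]
Take square roots, integrate over $U_j=\{\psi_j>-M\}$, and apply the Cauchy--Schwarz inequality. With $\rho_j=\max(\psi_j,-M)$, we obtain
\begin{equation}\label{eq:pop}
c_j\,\lambda_j(U_j)^2\le\binom nk\big((\alpha+t\omega)^k\cdot\omega'^l\big)\int_XG_j\wedge(A+dd^c\rho_j)^l .
\end{equation}

We have
\[
(A+dd^c\rho_j)^l-A^l=dd^c\rho_j\wedge\sum_{i=0}^{l-1}A^i\wedge(A+dd^c\rho_j)^{l-1-i}
\]
and $|\rho_j|\le M$. By \eqref{eq:small} and Lemma~\ref{lem:conv}(1), the last integral in \eqref{eq:pop} tends to $\int G\wedge A^l$. This equals $t^l\Lambda$ by Lemma~\ref{lem:pair}. Let $j\to\infty$ and then $M\to\infty$ in \eqref{eq:pop}, using Lemma~\ref{lem:conv}(2) on the left. The result is
\[
(\alpha+t\omega)^n\,\Lambda'\le\binom nkt^l\big((\alpha+t\omega)^k\cdot\omega'^l\big)\Lambda .
\]
Since $(\alpha+t\omega)^n\ge\binom nkt^l\,\alpha^k\cdot\omega^l$, letting $t\to0$ gives $(\alpha^k\cdot\omega^l)\Lambda'\le(\alpha^k\cdot\omega'^l)\Lambda$. Exchanging $\omega$ and $\omega'$ gives equality.
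\end{proof}

\section{Limits of Calabi--Yau Metrics}\label{sec:limits}

Consider a nontangential sequence $\alpha+t_j\beta_j$. After passing to a subsequence, we can represent $\beta_j$ by K\"ahler forms $\omega_j$ that converge smoothly to a K\"ahler form $\omega$. Write
\[
\CY(\alpha+t_j\beta_j)=\theta+t_j\omega_j+dd^c\varphi_j,\qquad\sup\varphi_j=0 .
\]
Along a further subsequence, $\varphi_j\to u$ in $L^1$, and $u\in\M$ by Theorem~\ref{thm:known}(d). We call $u$ a \emph{limit potential with direction $\omega$}. To prove that the nontangential limit exists, it suffices to show that any two limit potentials differ by a constant.

\subsection{The limit equation}

\begin{lemma}\label{lem:var}
Let $(\Theta,p)$ be admissible, and suppose that the volume form $\CY(\beta)^d\wedge\Theta$ is a constant multiple of $\mu$ for each K\"ahler class $\beta$. If $u$ is a limit potential with direction $\omega$, then
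\begin{equation}\label{eq:var}
\int(u-w)\,d\mu\le\int(u-w)\,d\nu_w^\omega,\qquad w\in\M .
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth, bounded, nonincreasing function $\chi\ge0$ on $\R$ which is constant near $\pm\infty$ and has slope $-1$ on an interval containing the range of $u-w$. Let $w_i,\Omega_i,\varepsilon_i$ be as in Theorem~\ref{thm:known}(e). Fix $j$, and take $i$ so large that $t_j\omega_j>\varepsilon_i\omega_0$. The forms
\[
A=\CY(\alpha+t_j\beta_j),\qquad A'=\Omega_i+(t_j\omega_j-\varepsilon_i\omega_0)
\]
are K\"ahler, and $A-A'=dd^cf$ with $f=\varphi_j-w_i$. By Stokes' theorem,
\[
\int\chi(f)\,(A^d-A'^d)\wedge\Theta=-\sum_{r=0}^{d-1}\int\chi'(f)\,df\wedge d^cf\wedge A^r\wedge A'^{d-1-r}\wedge\Theta\ge0 .
\]
Keep only the term of degree $p$ in $\Omega_i$ in the expansion of $A'^d$, and let $i\to\infty$. Lemma~\ref{lem:conv} gives
\[
\binom dpt_j^{d-p}\int\chi(\varphi_j-w)\np{T_w^p}\wedge\omega_j^{d-p}\wedge\Theta\le c_j\int\chi(\varphi_j-w)\,d\mu ,
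\]
where
\[
c_j=(\alpha+t_j\omega_j)^d\cdot\Theta=\binom dpt_j^{d-p}\big(\alpha^p\cdot\omega^{d-p}\cdot\Theta+o(1)\big).
\]
Convergence in $L^1$ of uniformly quasi-psh functions implies that $\limsup\varphi_j\le u$ at every point. Also $\omega_j\ge(1-o(1))\omega$. We apply Fatou's lemma on the left and convergence in measure on the right, and obtain
\[
\int\chi(u-w)\,d\nu_w^\omega\le\int\chi(u-w)\,d\mu .
\]
Both measures have mass one, so this is \eqref{eq:var}.
\end{proof}

\begin{theorem}\label{thm:main}
If the nef class $\alpha\neq0$ has full mass, then $\CY$ has a nontangential limit $T$ at $\alpha$. It is the unique positive current with minimal singularities in $\alpha$ such that \eqref{eq:limit} holds for all $g\in\D$, for one and hence every K\"ahler form $\omega$.
\end{theorem}

\begin{proof}
Let $u$ be a limit potential with direction $\omega$, and let $g\in\D$. Apply Lemma~\ref{lem:var}, for the pair $(1,k)$, to $w_s=P_\theta(u+sg)$ with $s>0$. Together with Theorem~\ref{thm:orth} it gives
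\[
s\int g\,d\nu^\omega_{w_s}=\int(w_s-u)\,d\nu^\omega_{w_s}\le\int(w_s-u)\,d\mu\le s\int g\,d\mu .
\]
We have $|w_s-u|\le s\|g\|_\infty$. Integrating by parts with Theorem~\ref{thm:known}(b), we find
\[
\Big|\int g\,(d\nu^\omega_{w_s}-d\nu^\omega_u)\Big|\le C_g\|w_s-u\|_\infty\longrightarrow0\qquad(s\to0).
\]
Hence $\int g\,d\nu_u^\omega\le\int g\,d\mu$. Replacing $g$ by $-g$ gives equality, so $T_u$ satisfies \eqref{eq:limit}.

By Theorem~\ref{thm:indep}, equation \eqref{eq:limit} does not depend on $\omega$. If $T_u$ and $T_v$ are two solutions with $u,v\in\M$, then $\int(u-v)\,d\nu_u^\omega=\int(u-v)\,d\nu_v^\omega$. So $u-v$ is constant by Theorem~\ref{thm:unique}.
\end{proof}

\subsection{Numerical dimension one}

\begin{lemma}\label{lem:dich}
Let $\Theta$ be a smooth closed weakly positive $(n-2,n-2)$-form such that $q(\beta,\gamma)=\beta\cdot\gamma\cdot\Theta$ has signature $(1,h^{1,1}-1)$ on $H^{1,1}(X,\R)$. If $q(\alpha,\alpha)=0$, then either $\M=V+\R$, or $\alpha$ has full mass in degree one.
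\end{lemma}

\begin{proof}
Let $\beta$ be the class of $\np{T_V}$. Both $\beta$ and $\alpha-\beta$ are pseudoeffective, so their pairings with the nef class $\alpha$ are nonnegative. These pairings add up to zero, so $q(\alpha,\beta)=0$. By \eqref{eq:psef}, $q(\beta,\beta)\ge0$. The signature of $q$ now forces $\beta=c\alpha$, and $c\ge0$.

Suppose that $c>0$. Then $c^{-1}\np{T_V}$ is a current $T_w\in\alpha$ with no mass on pluripolar sets, so $\np{T_w}=T_w$. Since $w\le V+C$, Theorem~\ref{thm:known}(a) shows that $\alpha$ has full mass in degree one.

Suppose that $c=0$. Then $\np{T_u}=0$ for all $u\in\M$, again by Theorem~\ref{thm:known}(a). For smooth $\rho$, Theorem~\ref{thm:known}(b) gives
\[
\int(u-V)\,dd^c\rho\wedge\omega_0^{n-1}=\int\rho\,(\np{T_u}-\np{T_V})\wedge\omega_0^{n-1}=0 .
\]
Thus $u-V$ is harmonic, and hence constant.
\end{proof}

\begin{theorem}\label{thm:ndone}
For every $X$ and $\mu$, the nontangential limit exists at every nef class of numerical dimension one. In particular, it exists at every nef class of a compact K\"ahler surface.
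\end{theorem}

\begin{proof}
Classes with $k=n$ are covered by Theorem~\ref{thm:main}. If $k=1<n$, the Hodge index theorem lets us apply Lemma~\ref{lem:dich} with $\Theta=\omega_0^{n-2}$. In the first alternative, all limit potentials differ by constants. In the second, Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Holomorphic symplectic manifolds}

Here the numerical dimension can be large, but the Ricci-flat metrics also solve an equation of degree two.

\begin{theorem}\label{thm:hk}
On a compact K\"ahler manifold with a holomorphic symplectic form, the Ricci-flat K\"ahler metrics have a nontangential limit at every nef class.
\end{theorem}

\begin{proof}
By \cite{Bea}, a finite \'etale cover of $X$ is a product of a torus and irreducible hyperk\"ahler manifolds. On this cover the $(1,1)$-classes split, and so do the Ricci-flat metrics. On the torus these metrics are constant forms, which depend linearly on the class. We may therefore assume that $X$ is irreducible hyperk\"ahler, with symplectic form $\sigma$ and $n=2m$.

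Put $\Theta=(\sigma\wedge\bar\sigma)^{m-1}$, a weakly positive form. On $H^{1,1}(X,\R)$, the form $q$ of Lemma~\ref{lem:dich} is a positive multiple of the Beauville--Bogomolov form. It has signature $(1,h^{1,1}-1)$, and $\gamma^n$ is a positive multiple of $q(\gamma,\gamma)^m$. By Theorem~\ref{thm:main} and Lemma~\ref{lem:dich}, it remains to treat the case where $q(\alpha,\alpha)=0$ and $\alpha$ has full mass in degree one. Then $(\Theta,1)$ is admissible, $\np{T_w}=T_w$ for $w\in\M$, and
\[
\nu_w^\omega=T_w\wedge\omega\wedge\Theta/q(\alpha,\omega).
\]

If $\Omega$ is a Ricci-flat K\"ahler form, then $\sigma$ is parallel and the holonomy group is $\mathrm{Sp}(m)$. Hence $\Omega\wedge\Theta=c\,\Omega^{n-1}$ for a constant $c>0$. In particular, $\Omega^2\wedge\Theta$ is a constant multiple of $\mu$, and Lemma~\ref{lem:var} applies.

Let $u,v$ be limit potentials with directions $\omega,\omega'$, and put $f=u-v$. In \eqref{eq:var} take $w=(1-s)u+sv$, divide by $s$, and let $s\to0$. Do the same with $u$ and $v$ exchanged. Since $\nu_w^\omega$ is affine in $w$, we obtain
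\begin{equation}\label{eq:hk}
\int f\,d\nu_v^{\omega'}\le\int f\,d\mu\le\int f\,d\nu_u^\omega .
\end{equation}

We claim that $\int g\,d\nu_w^\omega$ is independent of $\omega$ for $g\in\D$ and $w\in\M$. We may take $g$ as in \eqref{eq:g}. By Lemma~\ref{lem:pair}, $G=gT_w\wedge\Theta$ is $dd^c$-closed and $G\cdot\alpha=0$. If $q(\alpha,\gamma)>0$, then for small $\varepsilon>0$ the class $\alpha+\varepsilon\gamma$ lies in the component of $\{q>0\}$ containing the K\"ahler cone. Such classes are pseudoeffective \cite{Huy,Bou}, so $G\cdot\gamma\ge0$ by \eqref{eq:psef}. A linear functional that is nonnegative on the half-space $\{q(\alpha,\cdot)>0\}$ is a multiple of $q(\alpha,\cdot)$. This proves the claim.

We can thus replace both $\omega$ and $\omega'$ in \eqref{eq:hk} by one Ricci-flat form $\Omega$. Then \eqref{eq:hk} says that $B_{\Omega^{n-1}}(f,f)\le0$. By Lemma~\ref{lem:B}, $B_{\Omega^{n-1}}(f,\rho)=0$ for all smooth $\rho$. So $f$ is harmonic, and hence constant.
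\end{proof}

\section{Dependence on the Direction}\label{sec:example}

We now show that the hypothesis of Theorem~\ref{thm:main} cannot simply be dropped.

\begin{theorem}\label{thm:example}
There are a projective fourfold $X$, a volume form $\mu$, a nef class $\alpha$ and K\"ahler classes $\beta,\beta'$ such that $\CY(\alpha+t\beta)$ and $\CY(\alpha+t\beta')$ converge to different currents as $t\to0^+$.
\end{theorem}

Let $F$ be the blow-up of $\PP^2=\{[y:x]:y\in\C^2,\ x\in\C\}$ at $[0:0:1]$, and write $(y|z)=y_1\bar z_1+y_2\bar z_2$. An element $\gamma\in\C^2$ acts on $\C^2\times F$ by the biholomorphism
\[
(z,[y:x])\longmapsto(z+\gamma,[y:x+(y|\gamma)]),
\]
which preserves $\zeta=x-(y|z)$. Let $X$ be the quotient by $\mathbb Z[i]^2$. The compact group $K=\C^2/\mathbb Z[i]^2$ acts on $X$, and $X$ is a $\PP^1$-bundle over $K\times\PP^1$.

Let $\pi:X\to\PP^1$ be the map $[y]$, and let $D$ be the divisor coming from the exceptional curve. Put $H=\pi^*c_1(\mathcal O(1))$ and $L=\{D\}+H$. The class $L$ is induced by $\mathcal O_{\PP^2}(1)$. It is relatively ample over $K\times\PP^1$, so $X$ is projective. It is also trivial on $D$. Hence
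\begin{equation}\label{eq:int}
H^2=0,\qquad L^2=L\cdot H,\qquad L^3=0 .
\end{equation}
We take $\alpha=L+H$. For a positive Hermitian $2\times2$ matrix $Q$, put
\[
\omega_Q=dd^c(Qz|z),\qquad\|y\|^2=(Q^{-1}y|y),\qquad r=|\zeta|/\|y\| ,
\]
and let $\eta_Q$ be the Fubini--Study form of mass one on $\PP^1$ with potential $\log\|y\|^2$. Let $\Sigma=\{r=0\}\subset X$. The fibres of $\pi|_\Sigma$ are $K$-orbits, so a measure $\lambda$ on $\PP^1$ has a unique $K$-invariant lift $\hat\lambda$ to $\Sigma$. Finally, define
\[
\Gamma(\varrho)=\min_{s>0}\,(2s\varrho+s^2-\log s^2)-1,\qquad\varrho\ge0 .
\]
Then $\Gamma(0)=0$ and $\Gamma(\varrho)=\log\varrho^2+O(1)$ at infinity. The minimizer satisfies $s\varrho+s^2=1$, and $\Gamma'=2s$. Therefore
\begin{equation}\label{eq:ode}
\varrho\,\Gamma'+\tfrac12\Gamma'^2=2 .
\end{equation}

\begin{lemma}\label{lem:St}
For $t>0$, the current
\[
S_t=[D]+\pi^*\eta_Q+t\omega_Q+dd^c\Gamma(\sqrt t\,r)\in L+t\omega_Q
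\]
is positive and has bounded potentials. The class $\alpha$ is nef, and $\alpha+t\omega_Q$ is K\"ahler. If $\eta$ is a K\"ahler form of mass one on $\PP^1$, then
\[
\frac{(S_t+\pi^*\eta)^4}{(\alpha+t\omega_Q)^4}=\hat\lambda,\qquad\text{where }\lambda=\tfrac13\eta_Q+\tfrac23\eta .
\]
\end{lemma}

\begin{proof}
The function
\begin{align*}
\Phi(z,y,x)&=t(Qz|z)+2|\zeta|+\|y\|^2/t\\
&=\max_{|p|=1}\Big\{\big|t^{1/2}Q^{1/2}z-p\,t^{-1/2}Q^{-1/2}y\big|^2+2\operatorname{Re}(px)\Big\}
\end{align*}
is psh. By Kiselman's minimum principle \cite{Kis}, so is
\[
\Psi=\inf_{s>0}\{\Phi(z,sy,sx)-\log s^2\}=t(Qz|z)+\log\|y\|^2+\Gamma(\sqrt t\,r)+\text{const}.
\]
The function $\Psi$ is locally bounded where $(y,x)\ne0$, and it is logarithmically homogeneous in $(y,x)$. It is a potential of $S_t$. This proves the first claim.

A class containing a positive current with bounded potentials is nef \cite{Dem}. Letting $t\to0$, we see that $L$ is nef, and so is $\alpha$. Since $\varepsilon L+H+t\omega_Q$ is K\"ahler for small $\varepsilon>0$, so is $\alpha+t\omega_Q$.

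Fix $y$. After a linear change of $(z,x)$, the function $\Psi$ becomes $|z|^2+\Gamma(\varrho)$ up to a constant, with $\varrho=|x-\bar z_1|$. Where $\varrho>0$, its complex Hessian in $(z_1,x)$ has determinant
\[
\frac14\Big(\Gamma''+\frac{\Gamma'}\varrho+\frac{\Gamma'\Gamma''}\varrho\Big),
\]
which vanishes by \eqref{eq:ode}. So, outside $\Sigma\cup D$, the smooth semipositive form $S_t$ has a null vector tangent to the fibre of $\pi$. The measure $(S_t+\pi^*\eta)^4$ therefore vanishes there, and it puts no mass on $D$. It is $K$-invariant, so it remains to compute its image under $\pi$.

Let $a=L\cdot H\cdot\omega_Q^2>0$. By \eqref{eq:int},
\[
\int S_t^4=6at^2,\qquad\{S_t\}^3\cdot H=3at^2,\qquad(\alpha+t\omega_Q)^4=18at^2 .
\]
The closed current $\pi_*S_t^3$ has degree zero, so it is the constant $3at^2$. The lift of $S_t^4$ to $\C^2\times F$ is the product of Lebesgue measure in $z$ and a measure on $\PP^1$, carried by $\{\zeta=0\}$. It is invariant under the maps $(z,y,x)\mapsto(gz,(g^*)^{-1}y,x)$ with $g^*Qg=Q$, since they preserve $\Psi$. These maps act transitively on $\PP^1$ and preserve $\eta_Q$. Hence $\pi_*S_t^4=6at^2\eta_Q$, and
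\[
\pi_*(S_t+\pi^*\eta)^4=6at^2\eta_Q+12at^2\eta .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
Choose $\mu$ with $\pi_*\mu=\eta_I$, where $I$ is the identity matrix. Take $Q$ so close to $I$ that $3\eta_I>\eta_Q$. We claim that
\begin{equation}\label{eq:exlim}
\CY(\alpha+t\omega_Q)\longrightarrow[D]+\pi^*\big(\tfrac32\eta_I+\tfrac12\eta_Q\big)\qquad(t\to0^+).
\end{equation}
The class $\beta_Q=\alpha+\omega_Q$ is K\"ahler, and $\alpha+t\beta_Q=(1+t)(\alpha+\frac t{1+t}\omega_Q)$. So $\CY(\alpha+t\beta_Q)$ has the same limit. The theorem then follows by comparing $Q=I$ with a nearby non-scalar matrix.

Write $[D]+2\pi^*\eta_Q=\theta+dd^c\psi$, so that $\psi+\log(1+r^2)$ is bounded. Let $\varphi_t$ be the normalized potential of $\CY(\alpha+t\omega_Q)$ relative to $\theta+t\omega_Q$, and put $U_t=\varphi_t-\psi$. Consider a sequence $t\to0$ along which $\varphi_t\to u$ in $L^1$, and put $U=u-\psi$. Since $u\in\M$, we have
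\[
-C\le U\le\log(1+r^2)+C\quad\text{on }X\setminus D .
\]

The function $U$ is psh on each connected manifold $\pi^{-1}([y])\setminus D$. Its maximum over $K$-orbits is psh there and depends only on $\zeta$. A psh function of $x-\bar z_1$ is convex in that variable, and a convex function on $\C$ with logarithmic growth is constant. So $U$ attains its maximum on $\pi^{-1}([y])\setminus D$, and is constant there. Thus $U=\bar U\circ\pi$ for a bounded function $\bar U$ on $\PP^1$.

Let $\rho$ be a smooth function on $\PP^1$ with $\eta=\eta_Q+dd^c\rho>0$. Put
\[
W_t=\Gamma(\sqrt t\,r)+\rho\circ\pi,\qquad\lambda_\rho=\eta_Q+\tfrac23dd^c\rho .
\]
Then $\CY(\alpha+t\omega_Q)-(S_t+\pi^*\eta)=dd^c(U_t-W_t)$. Choose $\chi$ as in the proof of Lemma~\ref{lem:var}, with slope $-1$ on the range of $\bar U-\rho$. The comparison principle for bounded potentials \cite{GZ} and Lemma~\ref{lem:St} give
\[
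\int\chi(U_t-W_t)\,d\hat\lambda_\rho\le\int\chi(U_t-W_t)\,d\mu .
\]
On $X\setminus D$ we have $W_t\to\rho\circ\pi$ and $\limsup U_t\le U$. Passing to the limit as in Lemma~\ref{lem:var}, we find
\begin{equation}\label{eq:exvar}
\int_{\PP^1}(\bar U-\rho)(\lambda_\rho-\eta_I)\ge0 .
\end{equation}

Choose $\rho_0$ with $\lambda_{\rho_0}=\eta_I$. Then $\eta_Q+dd^c\rho_0=\frac32\eta_I-\frac12\eta_Q>0$. So we may take $\rho=\rho_0+s\xi$ in \eqref{eq:exvar}, for any smooth $\xi$ and small $s$ of either sign. This gives $\int(\bar U-\rho_0)\,dd^c\xi=0$, so $\bar U-\rho_0$ is constant almost everywhere. Hence $T_u=[D]+\pi^*(2\eta_Q+dd^c\rho_0)$, which is the current in \eqref{eq:exlim}.
\end{proof}

\section{Open Problems}\label{sec:open}

We close with three questions.

\medskip
\noindent$(1)$ \emph{The remaining Ricci-flat case.} By the decomposition theorem \cite{Bea} and the results above, only one case is left. The manifold is a simply connected Calabi--Yau manifold with holonomy $\mathrm{SU}(n)$, $n\ge3$, and $\alpha$ is a nef class with $2\le k\le n-1$ that does not have full mass. For rational classes, the numerical semiampleness theorem announced in \cite{OAI} provides a smooth semipositive representative, so such a class would have to be irrational. Does one exist? The fourfold of Section~\ref{sec:example} has $c_1\ne0$ and gives no information on this point.

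\medskip
\noindent$(2)$ \emph{Other modes of approach.} In Theorem~\ref{thm:example} the limit depends on the ray, but it exists along each ray that we consider. Does $\CY(\alpha+t\beta)$ converge for every $X$, $\mu$, $\alpha$ and fixed K\"ahler class $\beta$? We have also not treated tangential approach. There the currents constructed in \cite{FT23} suggest that different limits occur already on K3 surfaces.

\medskip
\noindent$(3)$ \emph{Regularity.} Our convergence is weak convergence of currents, or equivalently $L^1$ convergence of normalized potentials. If $\alpha$ has a smooth semipositive representative, is the potential of the solution of \eqref{eq:limit} continuous, and do the potentials converge uniformly?

\begin{thebibliography}{99}

\bibitem{ACLR} P. \AA hag, R. Czy\.z, C. H. Lu, A. Rashkovskii, \emph{Geodesic connectivity and rooftop envelopes in the Cegrell classes}, arXiv preprint, 2024.
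\bibitem{Bea} A. Beauville, \emph{Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle}, J. Differential Geom. 18 (1983).
\bibitem{BB} R. Berman, S. Boucksom, \emph{Growth of balls of holomorphic sections and energy at equilibrium}, Invent. Math. 181 (2010).
\bibitem{Blo} Z. B\l ocki, \emph{Uniqueness and stability for the complex Monge--Amp\`ere equation on compact K\"ahler manifolds}, Indiana Univ. Math. J. 52 (2003).
\bibitem{BK} Z. B\l ocki, S. Ko\l odziej, \emph{On regularization of plurisubharmonic functions on manifolds}, Proc. Amer. Math. Soc. 135 (2007).
\bibitem{Bou} S. Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. 37 (2004).
\bibitem{BEGZ} S. Boucksom, P. Eyssidieux, V. Guedj, A. Zeriahi, \emph{Monge--Amp\`ere equations in big cohomology classes}, Acta Math. 205 (2010).
\bibitem{Chi} I. Chiose, \emph{The K\"ahler rank of compact complex manifolds}, J. Geom. Anal. 26 (2016).
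\bibitem{DZZ} Q.-T. Dang, L. Zhang, B. Zhou, \emph{Uniqueness and stability of Monge--Amp\`ere potentials in big cohomology classes}, arXiv:2609.00810.
\bibitem{DDL18} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Monotonicity of nonpluripolar products and complex Monge--Amp\`ere equations with prescribed singularity}, Anal. PDE 11 (2018).
\bibitem{DDL21} T. Darvas, E. Di Nezza, C. H. Lu, \emph{The metric geometry of singularity types}, J. Reine Angew. Math. 771 (2021).
\bibitem{DDL23} T. Darvas, E. Di Nezza, C. H. Lu, \emph{Relative pluripotential theory on compact K\"ahler manifolds}, arXiv:2303.11584.
\bibitem{Dem} J.-P. Demailly, \emph{Regularization of closed positive currents and intersection theory}, J. Algebraic Geom. 1 (1992).
\bibitem{DPS} J.-P. Demailly, T. Peternell, M. Schneider, \emph{Compact complex manifolds with numerically effective tangent bundles}, J. Algebraic Geom. 3 (1994).
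\bibitem{DGG} E. Di Nezza, V. Guedj, H. Guenancia, \emph{Families of singular K\"ahler--Einstein metrics}, J. Eur. Math. Soc. 25 (2023).
\bibitem{FT18} S. Filip, V. Tosatti, \emph{Smooth and rough positive currents}, Ann. Inst. Fourier 68 (2018).
\bibitem{FT23} S. Filip, V. Tosatti, \emph{Canonical currents and heights for K3 surfaces}, Camb. J. Math. 11 (2023).
\bibitem{GW} M. Gross, P. M. H. Wilson, \emph{Large complex structure limits of K3 surfaces}, J. Differential Geom. 55 (2000).
\bibitem{GZ} V. Guedj, A. Zeriahi, \emph{Degenerate complex Monge--Amp\`ere equations}, EMS Tracts in Mathematics 26, 2017.
\bibitem{GPTW} B. Guo, D. H. Phong, F. Tong, C. Wang, \emph{On $L^\infty$ estimates for Monge--Amp\`ere and Hessian equations on nef classes}, Anal. PDE 17 (2024).
\bibitem{HT} H.-J. Hein, V. Tosatti, \emph{Smooth asymptotics for collapsing Calabi--Yau metrics}, Comm. Pure Appl. Math. 78 (2025).
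\bibitem{Huy} D. Huybrechts, \emph{Erratum: Compact hyperk\"ahler manifolds: basic results}, Invent. Math. 152 (2003).
\bibitem{Kis} C. O. Kiselman, \emph{The partial Legendre transformation for plurisubharmonic functions}, Invent. Math. 49 (1978).
\bibitem{KU} T. Koike, T. Uehara, \emph{A gluing construction of K3 surfaces}, arXiv:1903.01444.
\bibitem{LX} B. Lehmann, J. Xiao, \emph{Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique 1 (2017).
\bibitem{Lu} C. H. Lu, \emph{Comparison of Monge--Amp\`ere capacities}, Ann. Polon. Math. 126 (2021).
\bibitem{OAI} OpenAI, \emph{Numerical semiampleness of nef adjoint classes on compact K\"ahler manifolds}, preprint, October 2026.
\bibitem{PSWZ} K. Pang, H. Sun, Z. Wang, X. Zhou, \emph{Capacity stability of complex Monge--Amp\`ere equations with moving prescribed singularities}, arXiv:2607.12797.
\bibitem{Pop} D. Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. 364 (2016).
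\bibitem{SSV} N. Sibony, A. Soldatenkov, M. Verbitsky, \emph{Rigid currents on compact hyperk\"ahler manifolds}, arXiv:2303.11362.
\bibitem{ST} J. Song, G. Tian, \emph{Canonical measures and K\"ahler--Ricci flow}, J. Amer. Math. Soc. 25 (2012).
\bibitem{Tos09} V. Tosatti, \emph{Limits of Calabi--Yau metrics when the K\"ahler class degenerates}, J. Eur. Math. Soc. 11 (2009).
\bibitem{Tos10} V. Tosatti, \emph{Adiabatic limits of Ricci-flat K\"ahler metrics}, J. Differential Geom. 84 (2010).
\bibitem{Tos20} V. Tosatti, \emph{Collapsing Calabi--Yau manifolds}, Surveys in Differential Geometry 23, International Press, 2020.
\bibitem{Tos21} V. Tosatti, \emph{Ricci-flat metrics and dynamics on K3 surfaces}, Boll. Unione Mat. Ital. 14 (2021).
\bibitem{WN} D. Witt Nystr\"om, \emph{Monotonicity of non-pluripolar Monge--Amp\`ere masses}, Indiana Univ. Math. J. 68 (2019).
\bibitem{Xia} M. Xia, \emph{Integration by parts formula for non-pluripolar products}, arXiv:1907.06359.
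\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge--Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978).

\end{thebibliography}

\end{document}
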